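# The Absolute Hom-Form of the Anabelian Conjecture for $p$-adic Curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an open homomorphism between arithmetic fundamental groups of hyperbolic curves over $p$-adic local fields arises from a morphism of schemes as soon as it respects the geometric subgroups. No assumption is made on the induced homomorphism between the Galois groups of the base fields. We prove the analogous statement for function fields of any dimension. For proper curves we show that a homomorphism arises from a finite morphism if and only if it has non-zero degree.

**Contents**

§0. Introduction
§1. Galois groups of local fields
§2. Roots of functions in étale covers of $p$-adic curves
§3. Finitely generated subgroups of arithmetic fundamental groups
§4. Geometricity of homomorphisms between the base Galois groups
§5. Geometricity of homomorphisms between arithmetic fundamental groups

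## §0. Introduction

Let $k$ be a finite extension of $\mathbb Q_p$ and $X$ a hyperbolic curve over $k$. Fix a set of primes $\Sigma$ containing $p$ and at least one other prime; it may be the set of all primes. Let $\Delta_X$ be the maximal pro-$\Sigma$ quotient of $\pi_1(X_{\bar k})$, and
$$1\to\Delta_X\to\Pi_X\xrightarrow{\ \mathrm{pr}\ }G_k\to1$$
the corresponding quotient of the fundamental exact sequence. Let $F$ be a second non-archimedean local field of characteristic $0$, and $Y$ a smooth, geometrically connected variety over $F$.

A dominant morphism of schemes $Y\to X$ induces an open homomorphism $\pi_1(Y)\to\Pi_X$. This homomorphism is *semi-absolute*, i.e., it maps $\pi_1(Y_{\bar F})$ into $\Delta_X$.

**The Absolute Hom-Problem.** *Does every open semi-absolute homomorphism $\varphi:\pi_1(Y)\to\Pi_X$ arise from a dominant morphism $Y\to X$?*

Such a $\varphi$ induces an open homomorphism $\alpha:G_F\to G_k$. If $\alpha$ comes from an embedding of fields, the answer is positive by [Mochizuki]. The difficulty is that $G_k$ does not determine $k$ (cf. [Jarden-Ritter]).

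Positive answers are known under additional Hodge–Tate conditions on $\alpha$ (cf. [Mochizuki1], §3, and [Hoshi]). The case of *isomorphisms* has been settled in stages.

- It was proved for isomorphisms preserving decomposition groups of closed points in [Mochizuki2], Corollary 2.9.
- It was proved for isomorphisms lifting to certain cuspidally two-step solvable Galois groups in [Saïdi], Theorem 3.
- It was proved for curves satisfying resolution of nonsingularities in [Lepage], and for all hyperbolic curves in [Mochizuki-Tsujimura].

The other main question of [Saïdi], the $p$-adic section conjecture, was recently settled in [OpenAI].

These results do not cover homomorphisms. A priori $\alpha$ may have a kernel, and it may annihilate the $p$-part of the Brauer group of $k$. The images of decomposition groups then need not be sections. Our main result is the following (cf. 5.1).

**Theorem 1.** *Let $\varphi:\pi_1(Y)\to\Pi_X$ be an **open** homomorphism. The following are equivalent.*

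*(i) $\varphi$ is **geometric**, i.e., up to an inner automorphism it arises from a dominant morphism of schemes $Y\to X$.*

*(ii) $\varphi$ is **semi-absolute**.*

*(iii) $\varphi$ is compatible with the $r$-adic **cyclotomic characters** for some prime $r$.*

*Moreover, the morphism in (i) is unique.*

Some condition is necessary (cf. [Mochizuki1], §2). If $Y$ is a split Mumford curve of genus $n$, then $\pi_1(Y)$ and $\pi_1(Y_{\bar F})$ surject compatibly onto a free profinite group of rank $n$. For large $n$ the latter surjects onto $\Pi_X$, and the composite is not geometric.

For proper curves there is a criterion which assumes neither openness nor compatibility with the projections (cf. 5.2).

**Theorem 2.** *Assume $X$ and $Y$ are **proper** hyperbolic curves. A continuous homomorphism $\varphi:\pi_1(Y)\to\Pi_X$ arises from a non-constant morphism $Y\to X$ **if and only if** it has **non-zero degree**, i.e., the map*
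$$\varphi^*:H^4(\Pi_X,\mathbb Q_p(2))\to H^4(\pi_1(Y),\varphi^*\mathbb Q_p(2))$$
*is non-zero.*

We also prove the birational form (cf. 5.3).

**Theorem 3.** *Let $K/k$ and $L/F$ be finitely generated regular field extensions, with $K\ne k$. Every open homomorphism $G_L\to G_K$ which maps $G_{L\bar F}$ into $G_{K\bar k}$ arises from a unique field embedding $K\hookrightarrow L$.*

In §3 we prove the following substitute for the section conjecture, which applies when $\alpha$ has a kernel.

**Theorem 4.** *Let $H\subset\Pi_X$ be a topologically finitely generated closed subgroup. Assume $\mathrm{pr}(H)$ is open and $H\cap\Delta_X$ is pro-$p$. Then either $H$ lies in a **decomposition group** of a closed point of the smooth compactification of $X$, or $\mathrm{cd}_p H\le1$.*

Theorem 4 rests on an approximation result proved in §2. For the full profinite group that result is contained in [OpenAI], Theorem 1.2, and we take the idea of covers with an exterior sheet from [OpenAI1]. We give a direct proof, since we need it for $\Sigma$-covers.

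The core of the paper is §4. We first use local Tate duality and the Bloch–Kato exponential to show that $\alpha$ is non-zero on $H^2$. Theorem 4 then shows that $\varphi$ sends points to points. The resulting map on points is induced by a $\mathbb Q_p$-linear map between the Lie algebras of the jacobians. As a curve of genus $\ge2$ is not a line in logarithmic coordinates, this map is semilinear for a single field embedding, and that embedding induces $\alpha$.

We make no claim about the case $\Sigma=\{p\}$, or about the section conjecture over number fields.

**Notations.** We fix $\ell\in\Sigma\setminus\{p\}$. We write $I_k\supset P_k$ for the inertia and wild inertia subgroups of $G_k$, and $\chi_k$ for the $p$-adic cyclotomic character, which has Hodge–Tate weight $1$.

Cohomology is continuous cohomology. If $H$ is topologically finitely generated and $\mathrm{cd}_pH\le1$, then $H^2(H,-)$ vanishes on finite-dimensional $\mathbb Q_p$-representations.

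Let $Z$ be a curve over $\bar k$. We write $Z^{\mathrm{an}}$ for its Berkovich space over $\mathbb C_p$, and $\mathcal H(\xi)$ for the completed residue field at $\xi\in Z^{\mathrm{an}}$. A *$\Sigma$-cover* is a connected finite étale cover dominated by a Galois étale cover whose degree has all its prime factors in $\Sigma$.

## §1. Galois groups of local fields

**1.1.** We use three standard facts (cf. [Neukirch-Schmidt-Wingberg], Chapter VII, and [Mochizuki1], Theorem 1.7).

- $G_k$ is topologically finitely generated.
- Open subgroups of $G_{\mathbb Q_p}$ have trivial centraliser.
- A topologically finitely generated closed normal subgroup of $G_k$ is trivial or open.

The next lemma is known (cf. [Mochizuki1], §3).

**Lemma 1.2.** *Let $\alpha:G_F\to G_k$ be surjective. Then $F$ has residue characteristic $p$, $\ker\alpha\subset P_F$, and $\alpha(I_F)=I_k$.*

*Proof.* The dimension of $H^1(U,\mathbb F_r)$ is unbounded as $U$ runs over the open subgroups exactly when $r$ is the residue characteristic. Inflation is injective on $H^1$, so $F$ has residue characteristic $p$.

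The tame quotient is $\hat{\mathbb Z}^{(p')}(1)\rtimes\hat{\mathbb Z}$, with faithful action. It has no non-trivial normal pro-$p$ subgroup, and its abelian normal subgroups lie in tame inertia. Hence $\alpha$ induces a surjection of tame quotients which respects tame inertia.

The induced surjection $\hat{\mathbb Z}\to\hat{\mathbb Z}$ is bijective. So the map on tame inertia is surjective, and therefore also bijective. Thus $\alpha^{-1}(P_k)=P_F$ and $\alpha^{-1}(I_k)=I_F$. ∎

The following is a variant of a lemma from [Pop].

**Lemma 1.3.** *Let $M$ be a complete rank one valued field of mixed characteristic $(0,p)$ with $M^\times/M^{\times p}$ finite. Then either $M$ is a finite extension of $\mathbb Q_p$, or $\mathrm{cd}_pG_M\le1$.*

*Proof.* Let $\mathcal O$ be the valuation ring and $\mathfrak m$ its maximal ideal, and normalise $v(p)=1$.

Suppose $v$ is discrete. A $p$-th power in $1+\mathfrak m$ lies in $1+\mathfrak m^2$. So the residue field is finite, and $M$ is finite over $\mathbb Q_p$.

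Suppose the value group is dense. For $a\in\mathcal O$ put
$$d(a)=\sup_{b\in\mathcal O}\min\{v(a-b^p),1\}.$$
On $\mathcal O^\times$ this function depends only on the class modulo $p$-th powers, so it takes finitely many values there. If $d(a)<1$ and $c\in\mathfrak m$ has small valuation, then
$$d(1+c^pa)=d(c^pa)=p\,v(c)+d(a).$$
This gives infinitely many values, a contradiction. Thus $d(a)=1$ for all $a$.

Choose $\varpi$ with $0<v(\varpi^p)<1$. Frobenius is surjective on $\mathcal O/\varpi^p$, and by iteration on $\mathcal O/p$. So $M$ is perfectoid. By [Scholze], Theorem 3.7, $G_M$ is the absolute Galois group of a field of characteristic $p$, whence $\mathrm{cd}_pG_M\le1$. ∎

## §2. Roots of functions in étale covers of $p$-adic curves

**2.1.** In this section $Z$ is a smooth, proper, connected curve of genus $\ge2$ over $\bar k$. We use *resolution of nonsingularities* in the following form (cf. [Mochizuki-Tsujimura], Theorem A and the formulation preceding it).

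> For every open disc $E\subset Z^{\mathrm{an}}$, some Galois $\Sigma$-cover of $Z$ has a type 2 point of positive genus lying over $E$.

Let $D_1,\dots,D_r\subset Z^{\mathrm{an}}$, $r\ge1$, be disjoint small open discs, with coordinates $z_i:D_i\xrightarrow{\sim}\{|z|<1\}$. Put
$$E_i=\{|z_i|<|p|^3\},\qquad E=\bigcup_iE_i,\qquad U=Z^{\mathrm{an}}\setminus E .$$
Then $U$ is a compact connected analytic domain.

**Lemma 2.2.** *There is a $\Sigma$-cover $Z^\sharp\to Z$, and a component $U^\sharp$ of the inverse image of $U$, such that $U^\sharp\to U$ is an isomorphism and $Z^{\sharp,\mathrm{an}}\setminus U^\sharp$ is **connected**.*

*Proof.* Choose a Galois $\Sigma$-cover $Z_1\to Z$ with points of positive genus over every $E_i$. By Galois transitivity, each component $B$ of the inverse image of $E$ contains such a point $\eta_B$.

There is a $\mathbb Z/\ell$-torsor on $Z_1$ which is trivial outside $B$ and has only one point over $\eta_B$. To construct it, choose a semistable model in which $\eta_B$ corresponds to a smooth component $C$. Refine the model so that the points specialising to $C$ and to no other component all lie in $B$. Glue a connected étale $\mathbb Z/\ell$-torsor on $C$ to the trivial torsor on the other components, and lift it to the model.

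Let $Z_2\to Z_1$ be the compositum of all $\mathbb Z/\ell$-torsors which are trivial over the inverse image of $U$, and let $Q=\mathrm{Gal}(Z_2/Z_1)$. Then $Z_2\to Z$ is a Galois $\Sigma$-cover. Call the components of the inverse images of $U$ and $E$ in $Z_2^{\mathrm{an}}$ the *$U$-pieces* and the *$E$-pieces*. There are finitely many of them. By construction:

(a) $Q$ permutes the $U$-pieces freely;

(b) every $E$-piece contains a point with non-trivial stabiliser in $Q$.

We claim that the complement of each $U$-piece is connected. Suppose not. Among the pairs $(U',N)$, where $U'$ is a $U$-piece with disconnected complement and $N$ is a component of that complement, choose one with $N$ minimal. The set $N$ is open and is a union of pieces. Its boundary is a non-empty subset of $U'$. As $N$ is not closed, it contains an $E$-piece.

Let $1\ne a\in Q$, so that $aU'\cap U'=\emptyset$ by (a). Suppose $aU'\subset N$. The connected set $Z_2^{\mathrm{an}}\setminus N$ then lies in one component of the complement of $aU'$. Any other component is a proper subset of $N$, contradicting minimality.

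Hence $aU'\cap N=\emptyset$, and likewise $U'\cap aN=\emptyset$. So $N$ and $aN$ are both components of the complement of $U'\cup aU'$. Their boundaries are non-empty and disjoint, so $N\cap aN=\emptyset$. This holds for all $a\ne1$, contradicting (b). The claim follows.

Finally, let $Z^\sharp$ be the quotient of $Z_2$ by the stabiliser in $\mathrm{Gal}(Z_2/Z)$ of a $U$-piece, and let $U^\sharp$ be the image of that piece. ∎

**Corollary 2.3.** *Some $\Sigma$-cover of $Z$ has a stable dual graph with first Betti number $\ge2$.*

*Proof.* Take $r=3$. Then $U^\sharp$ and the closure of its complement are connected closed sets which meet in exactly three points. ∎

**Proposition 2.4.** *Let $f\in\bar k(Z)^\times$ and $\xi\in Z^{\mathrm{an}}\setminus Z(\bar k)$. There is a Galois $\Sigma$-cover $Z'\to Z$ such that $f$ is a **$p$-th power** in $\mathcal H(\xi')$ for every $\xi'$ over $\xi$.*

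*Proof.* We may assume $f$ is non-constant. Write $\mathrm{div}f=\sum n_ia_i$. Choose the discs $D_i$ centred at $a_i$, and so small that they miss $\xi$ and $fz_i^{-n_i}$ is the $p$-th power of a unit on $D_i$. Apply Lemma 2.2 and identify $U^\sharp$ with $U$.

Put $U_0=Z^{\mathrm{an}}\setminus\bigcup D_i\subset U^\sharp$ and $\Omega=Z^{\sharp,\mathrm{an}}\setminus U_0$. The open set $\Omega$ is obtained by attaching the annuli $\{|p|^3\le|z_i|<1\}$ to the complement of $U^\sharp$. So it is connected.

Glue to $\Omega$ the discs $D_i^\infty=\{|z_i|>|p|^3\}\cup\{\infty_i\}$ along the annuli $\{|p|^3<|z_i|<1\}$. The result is a smooth, proper, connected analytic curve, hence a projective curve $\Omega^c$ over $\mathbb C_p$. Since $\sum n_i=0$ and $\mathrm{Pic}^0(\Omega^c)$ is divisible, there is a rational function $h$ on $\Omega^c$ with
$$\mathrm{div}\,h\equiv-\sum n_i\infty_i\pmod p .$$
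Extracting a $p$-th root of $h$ and normalising gives a $\mu_p$-torsor on $\Omega$.

On $D_i^\infty$, the function $hz_i^{-n_i}$ is the $p$-th power of a meromorphic function times a unit $u_i$ with $u_i(\infty_i)=1$. We have $|u_i-1|\le|p^3/z_i|$. So $u_i$ is a $p$-th power on $\{|z_i|>|p|\}$. The torsors defined by $h$ and by $f$ are therefore isomorphic on each annulus $A_i=\{|p|<|z_i|<1\}$.

The open sets $\Omega$ and $U_0\cup\bigcup A_i$ cover $Z^{\sharp,\mathrm{an}}$, and their intersection is $\bigsqcup A_i$. Glue the torsor of $h$ on the first to the torsor of $f$ on the second. By GAGA, and the invariance of étale covers under $\bar k\subset\mathbb C_p$, we obtain a $\mu_p$-torsor on $Z^\sharp$. Its fibre at $\xi\in U_0$ is given by $f^{1/p}$.

Let $Z'\to Z$ be a Galois $\Sigma$-cover which dominates $Z^\sharp$ and trivialises this torsor. Then $f$ is a $p$-th power at one point over $\xi$, and by transitivity at all of them. ∎

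## §3. Finitely generated subgroups of arithmetic fundamental groups

Let $Z$ run over the smooth compactifications, of genus $\ge2$, of the covers of $X_{\bar k}$ defined by open subgroups of $\Delta_X$ which are normal in $\Pi_X$. Put
$$\widetilde K=\bigcup_Z\bar k(Z),\qquad\mathcal T=\varprojlim_Z Z^{\mathrm{an}} .$$
The group $\Pi_X=\mathrm{Gal}(\widetilde K/k(X))$ acts on the compact space $\mathcal T$. A point of $\mathcal T$ is either a compatible system of $\bar k$-points, or it defines an absolute value on $\widetilde K$ extending that of $\bar k$.

For sections the following lemma is the main theorem of [Pop-Stix].

**Lemma 3.1.** *A subgroup $H$ as in Theorem 4 fixes a point of $\mathcal T$.*

*Proof.* By compactness it suffices to find a fixed point in each $Z^{\mathrm{an}}$. Let $\mathcal G$ be the pro-$\ell$ semi-graph of anabelioids of the stable reduction of $Z$. Its fundamental group is the maximal pro-$\ell$ quotient $\Delta_Z^\ell$ of $\pi_1(Z)$.

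We apply [Hoshi-Mochizuki], Theorem A(i). It concerns an arbitrary profinite group $H$ acting on $\Delta_Z^\ell$, with outer action through $\mathrm{Aut}(\mathcal G)$. It states that $H$ stabilises a vertex or an edge of the universal pro-$\ell$ cover of $\mathcal G$, provided that:

(a) the $\ell$-adic cyclotomic character of the action has open image;

(b) the outer action is of ENN-type, i.e., $H$ has a closed normal subgroup $I$ such that each open $J\subset I$ acts through its maximal torsion-free abelian pro-$\ell$ quotient, by an outer representation of NN-type.

The inertia action on a stable curve is the basic example of an outer representation of NN-type.

Our group $H$ acts on $\Delta_Z^\ell$ by conjugation. Condition (a) holds because $\mathrm{pr}(H)$ is open.

For (b), choose an open normal subgroup $\Pi'\subset\Pi_X$ which defines a model of $Z$ with stable reduction over a finite extension $k'$. Put $I=H\cap\Pi'\cap\mathrm{pr}^{-1}(I_k)$. Each open $J\subset I$ is an extension of an open subgroup of $I_{k'}$ by a pro-$p$ group. So its maximal pro-$\ell$ quotient is $\mathbb Z_\ell$, and it acts by the inertia action on the stable model.

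Thus $H$ stabilises a vertex or an edge of the stable skeleton of $Z^{\mathrm{an}}$. It fixes that vertex, or the midpoint of that edge. ∎

**3.2. Proof of Theorem 4.** Let $\xi\in\mathcal T$ be fixed by $H$. If $\xi$ is a system of $\bar k$-points, then $H$ lies in its decomposition group. Otherwise $\xi$ defines an $H$-invariant absolute value on $\widetilde K$.

For $H'\subset H$ open, let $M_{H'}$ be the completion of $\widetilde K^{H'}$. Put $M=M_H$ and $\widetilde M=\bigcup M_{H'}$. By invariance of the absolute value, $\widetilde M/M$ is Galois with group $H$.

By Proposition 2.4 the $p$-th powers are dense in $\widetilde K$. Elements of $M_{H'}$ close to $1$ are $p$-th powers. Hence $\widetilde M^\times$ is $p$-divisible. The Kummer sequence and Hilbert 90 give
$$M^\times/M^{\times p}\cong H^1(H,\mu_p),\qquad H^2(H',\mu_p)\hookrightarrow\mathrm{Br}(M_{H'})[p].$$
The first group is finite because $H$ is finitely generated. The field $M$ contains $k(X)$, so it is not finite over $\mathbb Q_p$. By Lemma 1.3, $\mathrm{cd}_pG_M\le1$.

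Therefore $H^2(H',\mu_p)=0$ for all open $H'\subset H$. Passing to a Sylow pro-$p$ subgroup gives $\mathrm{cd}_pH\le1$. ∎

**Corollary 3.3.** *Let $\alpha:G_F\to G_k$ be open, and assume $\alpha^*$ is non-zero on $H^2(G_k,\mathbb Q_p(1))$. Then every lifting $G_F\to\Pi_X$ of $\alpha$ has image in a decomposition group of a closed point of the smooth compactification of $X$.*

*Proof.* By 1.1 and Lemma 1.2 the image $H$ satisfies the hypotheses of Theorem 4. The map $\alpha^*$ factors through $H^2(H,\mathbb Q_p(1))$, so $\mathrm{cd}_pH\ge2$. ∎

For $\alpha=\mathrm{id}$, $X$ proper, and $\Sigma$ the set of all primes, this is the $p$-adic section conjecture of [OpenAI].

## §4. Geometricity of homomorphisms between the base Galois groups

The following is the main result of this section.

**Theorem 4.1.** *Let $L/F$ be a finitely generated regular extension. Let $\varphi:G_L\to\Pi_X$ be an open homomorphism which maps $G_{L\bar F}$ into $\Delta_X$, and let $\alpha:G_F\to G_k$ be the induced map. Then $F$ is $p$-adic, and there is a field isomorphism $\sigma:\bar F\to\bar k$ over $\mathbb Q_p$ such that*
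$$\alpha(\gamma)=\sigma\gamma\sigma^{-1}\qquad\text{for all }\gamma\in G_F .$$

By Lemma 1.2 the field $F$ is $p$-adic and $\ker\alpha$ is pro-$p$. Two homomorphisms $G_F\to\mathrm{Gal}(\bar k/\mathbb Q_p)$ with open image which agree on an open subgroup are equal, by 1.1. So we may freely replace $G_L$ and $\Pi_X$ by open subgroups.

### 4.2. Reductions

For $X$ proper of genus $g$, write $J_X$ for its jacobian and $V=\Delta_X^{\mathrm{ab}}\otimes\mathbb Q_p=V_pJ_X$. Let $W\subset V$ be the subspace spanned by the image of $G_{L\bar F}$. We reduce to the following situation, in which $\varphi$ is no longer required to be open.

$(*)$ *$X$ is proper of genus $g\ge2$, $\alpha$ is open, and $W$ contains a $G_k$-stable line $V_0\cong\mathbb Q_p(1)$.*

Use Corollary 2.3 to pass to a cover, and then compactify. We may thus assume that $\varphi$ is surjective, that $X$ is proper, and that its stable dual graph $\Gamma$ has first Betti number $b\ge2$.

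The group $N=\varphi(G_{L\bar F})$ is normal in $\Delta_X$. The quotient $\Delta_X/N$ is a quotient of $\ker\alpha$, so it is pro-$p$.

Let $X'\to X$ be the cover defined by a connected $\mathbb Z/\ell$-cover $\Gamma'\to\Gamma$, taken over a field where it has split stable reduction. As $\ell\ne p$, some $n\in N$ generates the covering group. The commutators $[n,\Delta_{X'}]$ lie in $N\cap\Delta_{X'}$, and they span $(n-1)V_pJ_{X'}$.

This space contains the non-invariant part of the toric subspace $H^1(\Gamma',\mathbb Q_p)(1)\subset V_pJ_{X'}$. That part has dimension $(\ell-1)(b-1)>0$. Replacing $X$ by $X'$, and $G_L$ by $\varphi^{-1}(\Pi_{X'})$, gives $(*)$.

Next we reduce to transcendence degree one. Let $T$ be the image of $G_{L\bar F}$ in $T_pJ_X$. The quotient $T/pT$ defines a connected étale cover of $S_{\bar F}$, for some smooth affine model $S$ of $L$. By Bertini's theorem there is a smooth, geometrically connected curve $C\subset S$ over which this cover stays connected.

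The field $L$ embeds into an iterated Laurent series field over $F(C)$. This gives a homomorphism $G_{F(C)}\to G_L$ over $G_F$ which lifts $G_{F(C)}\to\pi_1(S)$. Its geometric part surjects onto $T/pT$, hence onto $T$. So $(*)$ is preserved.

We may therefore assume $(*)$ with $L=F(Y)$, where for the rest of §4 $Y$ denotes a smooth proper curve. Enlarge $F$, and replace $k$ by the fixed field of $\alpha(G_F)$. We can then arrange that:

- $\alpha$ is surjective and $\mu_{2p}\subset F$;
- there are points $y_0\in Y(F)$ and $x_0\in X(k)$;
- $[k:\mathbb Q_p]>2g+1$ and $[F:\mathbb Q_p]>2g+1$.

We regard representations of $G_k$ as representations of $G_F$ through $\alpha$.

### 4.3. Evaluation at points

Let $F'/F$ be finite and $y\in Y(F')$. A decomposition group of $y$ in $G_{LF'}$ has the form $I_y\rtimes s_y(G_{F'})$, with $I_y\cong\hat{\mathbb Z}(1)$. Put
$$t_y=\varphi\circ s_y,\qquad H_y=t_y(G_{F'}).$$
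The group $H_y$ satisfies the hypotheses of Theorem 4. Since $X$ is proper, decomposition groups of its closed points meet $\Delta_X$ trivially.

**Lemma 4.3.1.** *The homomorphism $\varphi$ annihilates the pro-$p$ part $I_{y,p}$ of $I_y$.*

*Proof.* Theorem 4 also applies to $H=\varphi(I_{y,p})H_y$. If $H$ lies in a decomposition group, then $H\cap\Delta_X=1$ and we are done.

Otherwise $\mathrm{cd}_pH\le1$. If $\varphi(I_{y,p})\ne1$, then it is a normal subgroup of $H$ isomorphic to $\mathbb Z_p$, because $\Delta_X$ is torsion-free. Together with a subgroup $\mathbb Z_p\subset H$ which injects into $G_k$, it generates a group $\mathbb Z_p\rtimes\mathbb Z_p$. This group has cohomological dimension $2$, a contradiction. ∎

For $x\in X(k')$, let $s_x:G_{k'}\to\Pi_X$ be an associated section. Let $c:\Pi_X\to V$ be the cocycle $\gamma\mapsto[\gamma\cdot s_{x_0}(\mathrm{pr}\,\gamma)^{-1}]$.

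By Lemma 4.3.1, $c\circ\varphi$ factors through $\pi_1(Y)$. It restricts to a $G_F$-equivariant map $\rho:V_pJ_Y\to V$ with image $W$.

Identify $J_Y(F')\otimes\mathbb Q$ with $\mathrm{Lie}\,J_Y\otimes_FF'$ by the logarithm. Let $\kappa_Y$ be the Kummer map from this space to $H^1(F',V_pJ_Y)$, and put $\lambda_Y(y)=\log[y-y_0]$. Define $\kappa_X$ in the same way. Both Kummer maps are injective. The usual description of sections on the jacobian gives, up to one common sign,
$$\delta(y):=t_y^*c-t_{y_0}^*c=\rho_*\kappa_Y\lambda_Y(y),\qquad s_x^*c=\kappa_X\log[x-x_0].\tag{4.1}$$

### 4.4. Curves in logarithmic coordinates

**Lemma 4.4.1.** *Let $F'/F$ and $k'/k$ be finite extensions. Let $x_1\in X(k')$, and put $\lambda_X(x)=\log[x-x_1]$.*

*(i) The set $\lambda_Y(Y(F'))$ spans $\mathrm{Lie}\,J_Y\otimes F'$ over $\mathbb Q_p$.*

*(ii) Let $A:\mathrm{Lie}\,J_Y\otimes F'\to\mathrm{Lie}\,J_X\otimes k'$ be a non-zero $\mathbb Q_p$-linear map which sends $\lambda_Y(Y(F'))$ into $\lambda_X(X(k'))$. Then $A$ is **semilinear** with respect to a unique $\mathbb Q_p$-embedding $\sigma:F'\to\bar k$.*

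*Proof.* Let $z$ be a local parameter at $y_0$, and $(e_j)$ a basis of $\mathrm{Lie}\,J_Y$. Near $y_0$ we have $\lambda_Y=\sum\lambda_j(z)e_j$. The $\lambda_j$ are convergent series without constant term. They are linearly independent, since the $d\lambda_j$ form a basis of the regular differentials.

Any $\mathbb Q_p$-linear map $A$ from $\mathrm{Lie}\,J_Y\otimes F'$ to a $\bar k$-vector space is uniquely a sum $\sum_\sigma A_\sigma$. Here $\sigma$ runs over the $\mathbb Q_p$-embeddings $F'\to\bar k$, and $A_\sigma$ is $\sigma$-semilinear. Thus $A\lambda_Y(z)$ is the value at $z_\sigma=\sigma(z)$ of the series
$$\Theta=\sum_\sigma\Theta_\sigma(z_\sigma),\qquad\Theta_\sigma=\sum_j\lambda_j^\sigma(z_\sigma)A_\sigma(e_j).$$
Moreover, $\Theta_\sigma=0$ only if $A_\sigma=0$.

The forms $\sigma(z)$ are an invertible linear transform of the $\mathbb Q_p$-coordinates of $z$. So a convergent series in the $z_\sigma$ which vanishes for all small $z$ is zero. Applying this to linear forms $A$ proves (i).

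For (ii), note that $\lambda_X$ is continuous with finite fibres on the compact space $X(k')$. So near $0$ its image is the union of finitely many germs, one for each point of $\lambda_X^{-1}(0)$. In suitable linear coordinates $u_1,\dots,u_g$, such a germ has equations $u_i=f_i(u_1)$ for $2\le i\le g$. The coordinates of $\lambda_X$ are linearly independent and $g\ge2$, so $f_2''\ne0$.

Convergent series form an integral domain, so $\Theta$ satisfies the equations of one of these germs identically. Put $\theta_\sigma=u_1(\Theta_\sigma)$. Then
$$\sum_\sigma u_i(\Theta_\sigma)=f_i\Big(\sum_\sigma\theta_\sigma\Big)\qquad(2\le i\le g).$$
Setting all variables but $z_\sigma$ equal to zero shows that $A_\sigma\ne0$ implies $\theta_\sigma\ne0$.

For $\sigma\ne\tau$, apply $\partial^2/\partial z_\sigma\partial z_\tau$ to the equation with $i=2$. This gives
$$f_2''\Big(\sum_\nu\theta_\nu\Big)\,\theta_\sigma'\,\theta_\tau'=0 .$$
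The first factor is non-zero, because $\sum\theta_\nu$ is a non-zero series without constant term. So exactly one $A_\sigma$ is non-zero. ∎

### 4.5. Non-vanishing on $H^2$

We recall the following from [Bloch-Kato], §3. Let $V'$ be a de Rham representation of $G_F$, and put $t(V')=D_{\mathrm{dR}}(V')/\mathrm{Fil}^0$. The functor $t$ is exact. There is a functorial map $\exp:t(V')\to H^1(F,V')$ whose kernel has $\mathbb Q_p$-dimension at most $\dim V'$. For $V'=V_pJ_Y$ this map is $\kappa_Y$.

The $G_F$-representations $W$ and $V_0$ are subquotients of $V_pJ_Y$. So they are de Rham, with Hodge–Tate weights in $\{0,1\}$.

**Lemma 4.5.1.**

*(i) There is a character $\psi:G_k\to\mathbb Z_p^\times$ with $\chi_F=\psi\circ\alpha$.*

*(ii) The subspace $\mathcal E=\exp t(V_0)$ has codimension $\le2$ in $H^1(F,V_0)$. Its image in $H^1(F,V)$ is non-zero, and lies in the span of the classes $\delta(y)$, $y\in Y(F)$.*

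*Proof.* Let $m\in\{0,1\}$ be the weight of $V_0$ as a $G_F$-representation. By [Sen], the character $(\chi_k\circ\alpha)\chi_F^{-m}$ has finite image on $I_F$. Since $\alpha(I_F)=I_k$, we must have $m=1$.

As $\ker\alpha\subset I_F$, the group $\chi_F(\ker\alpha)$ is finite. It is trivial because $\mu_{2p}\subset F$. This proves (i).

Put $n=[F:\mathbb Q_p]$. Since $m=1$, we have $\dim\mathcal E\ge n-1$ and $H^0(F,V_0)=0$. The Euler characteristic formula gives $\dim H^1(F,V_0)\le n+1$. The kernel of $H^1(F,V_0)\to H^1(F,V)$ has dimension at most $2g-1<n-1$. So the image of $\mathcal E$ is non-zero.

Finally, $t(V_pJ_Y)$ surjects onto $t(W)\supset t(V_0)$. So the image of $\mathcal E$ lies in the image of $\rho_*\kappa_Y$. By (4.1) and Lemma 4.4.1(i), the latter is spanned by the $\delta(y)$. ∎

**Proposition 4.5.2.** *The map $\alpha^*:H^2(G_k,\mathbb Q_p(\psi))\to H^2(G_F,\mathbb Q_p(1))$ is **non-zero**.*

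*Proof.* Suppose it is zero. For $\zeta\in H^1(k,V^\vee(\psi))$ put
$$b_\zeta=c\cup\mathrm{pr}^*\zeta\in H^2(\Pi_X,\mathbb Q_p(\psi)).$$
We claim that $t_y^*b_\zeta=0$ for every $y\in Y(F)$. This is clear if $\mathrm{cd}_pH_y\le1$. Otherwise Theorem 4 gives $H_y\cap\Delta_X=1$. Then $t_y=s\circ\alpha$ for a section $s$, and $t_y^*b_\zeta=\alpha^*s^*b_\zeta=0$.

Subtracting the value at $y_0$ gives $\delta(y)\cup\alpha^*\zeta=0$ for all $y\in Y(F)$. Let $\zeta_0\in H^1(k,V_0^\vee(\psi))$ be the image of $\zeta$. By Lemma 4.5.1(ii), the class $\alpha^*\zeta_0\in H^1(F,V_0^\vee(1))$ is orthogonal to $\mathcal E$.

By local Tate duality, the orthogonal complement of $\mathcal E$ has dimension at most $2$. Since $\alpha$ is surjective, $\alpha^*$ is injective on $H^1$. So the classes $\zeta_0$ form a space of dimension at most $2$.

On the other hand, $\dim H^1(k,V_0^\vee(\psi))\ge[k:\mathbb Q_p]$. The classes $\zeta_0$ form a subspace of codimension at most
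$$\dim H^2\big(k,(V/V_0)^\vee(\psi)\big)\le2g-1 .$$
Hence $[k:\mathbb Q_p]\le2g+1$, contrary to 4.2. ∎

### 4.6. Proof of Theorem 4.1

Choose $\beta\in H^2(G_k,\mathbb Q_p(\psi))$ with $\alpha^*\beta\ne0$. Let $F'/F$ be finite Galois, and let $k'$ be the fixed field of $\alpha(G_{F'})$.

For $y\in Y(F')$, the class $t_y^*\mathrm{pr}^*\beta$ is the restriction of $\alpha^*\beta$ to $G_{F'}$, so it is non-zero. Hence $\mathrm{cd}_pH_y\ge2$. By Theorem 4, $t_y=s_{x(y)}\circ\alpha$ for some point $x(y)\in X(k')$.

Take $x_1=x(y_0)$ in Lemma 4.4.1. Then (4.1) reads
$$\rho_*\kappa_Y\lambda_Y(y)=\alpha^*\kappa_X\lambda_X(x(y))\qquad\text{in }H^1(F',V).$$
The map $\alpha^*\kappa_X$ is injective, and the $\lambda_Y(y)$ span. So there is a unique $\mathbb Q_p$-linear map
$$A_{F'}:\mathrm{Lie}\,J_Y\otimes F'\to\mathrm{Lie}\,J_X\otimes k'\qquad\text{with}\qquad\alpha^*\kappa_XA_{F'}=\rho_*\kappa_Y .$$
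It sends $\lambda_Y(y)$ to $\lambda_X(x(y))$.

By uniqueness, the maps $A_{F'}$ are compatible as $F'$ grows, and they are equivariant with respect to $\alpha$. Write $A$ for their union. By Lemma 4.5.1(ii) we have $A_F\ne0$.

By Lemma 4.4.1(ii), each $A_{F'}$ is semilinear for a unique embedding $F'\to\bar k$. These embeddings glue to a $\mathbb Q_p$-embedding $\sigma:\bar F\to\bar k$. It is an isomorphism, as both fields are algebraic closures of $\mathbb Q_p$.

Choose $v\in\mathrm{Lie}\,J_Y$ with $Av\ne0$. The vector $Av$ is $k$-rational. For $\gamma\in G_F$ and $a\in\bar F$ we get
$$\sigma(\gamma a)\,Av=A\big(\gamma(av)\big)=\alpha(\gamma)\big(A(av)\big)=\alpha(\gamma)(\sigma a)\,Av .$$
Thus $\alpha(\gamma)=\sigma\gamma\sigma^{-1}$. ∎

## §5. Geometricity of homomorphisms between arithmetic fundamental groups

We use the relative theorems [Mochizuki], Theorems A and B, over the $p$-adic field $F$. They state the following.

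- Open homomorphisms over $G_F$ from the fundamental group of a smooth $F$-variety to that of a hyperbolic $F$-curve, up to geometric conjugation, correspond bijectively to dominant $F$-morphisms.
- The same holds for absolute Galois groups of function fields over $F$ and $F$-embeddings.

The first statement is proved there for geometrically pro-$p$ groups. The pro-$\Sigma$ form follows by applying it to all open subgroups of the target.

**5.1. Proof of Theorem 1.** A morphism of schemes $Y\to X$ lies over a continuous embedding $k\hookrightarrow F$. Indeed, the principal units of $k$ are $n$-divisible for all $n$ prime to $p$. So they map to constants, and then to units of $\mathcal O_F$. This forces $k\subset F$ and $\mathcal O_k\subset\mathcal O_F$. In particular, (i) implies (iii).

Assume (iii). The image of $\pi_1(Y_{\bar F})$ in $G_k$ is topologically finitely generated, and it is normal in an open subgroup. It is annihilated by a cyclotomic character, so it is not open. By 1.1 it is trivial, which gives (ii).

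Assume (ii). Apply Theorem 4.1 to the composite $G_{F(Y)}\to\pi_1(Y)\to\Pi_X$. Since $\sigma G_F\sigma^{-1}\subset G_k$, the map $\sigma^{-1}$ restricts to an embedding $k\hookrightarrow F$, and this embedding induces $\alpha$.

Thus $\varphi$ factors through an open homomorphism over $G_F$
$$\pi_1(Y)\to\Pi_X\times_{G_k}G_F=\Pi_{X_F}.$$
By the relative theorem, this arises from a unique dominant $F$-morphism $Y\to X_F$. This gives (i).

Finally, $\alpha$ determines $\sigma$ by 1.1. So the class of $\varphi$ determines the embedding $k\hookrightarrow F$, and hence the morphism. ∎

**5.2. Proof of Theorem 2.** Let $\beta$ generate $H^2(G_k,\mathbb Q_p(1))$, and let $\omega\in H^2(\Pi_X,\mathbb Q_p(1))$ be the class of an ample line bundle. Then $\mathrm{pr}^*\beta\cup\omega$ generates $H^4(\Pi_X,\mathbb Q_p(2))$. Its pull-back under a non-constant morphism is non-zero.

Conversely, suppose $\varphi^*(\mathrm{pr}^*\beta\cup\omega)\ne0$. The image $G'$ of $\pi_1(Y)$ in $G_k$ is topologically finitely generated, and $\beta$ is non-zero on it. So $\mathrm{cd}_pG'\ge2$. Lemma 1.3, applied to the completion of the fixed field of $G'$, shows that $G'$ is open.

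By Poincaré and Tate duality, $H^4(\pi_1(Y),\varphi^*\mathbb Q_p(2))\ne0$ forces $(\chi_k\circ\mathrm{pr}\circ\varphi)^2=\chi_F^2$. As in 5.1, it follows that $\varphi$ is semi-absolute.

Hence $\varphi^*\mathrm{pr}^*\beta$ is inflated from $G_F$. Since $G_F$ has cohomological dimension $2$, the Hochschild–Serre filtration shows that $\varphi^*\omega$ has non-zero restriction to $\pi_1(Y_{\bar F})$.

Let $\Delta'\subset\Delta_X$ be any open subgroup containing $\varphi(\pi_1(Y_{\bar F}))$. The map $H^2(\Delta',\mathbb Q_p)\to H^2(Y_{\bar F},\mathbb Q_p)$ is then non-zero. The cup product on $H^1(\Delta',\mathbb Q_p)$ is non-degenerate, so this group injects into $H^1(Y_{\bar F},\mathbb Q_p)$.

This bounds the genus of the cover defined by $\Delta'$, and hence the index of $\Delta'$. So $\varphi(\pi_1(Y_{\bar F}))$ is open in $\Delta_X$. Thus $\varphi$ is open, and Theorem 1 applies. ∎

**5.3. Proof of Theorem 3.** Choose an element of $K$ which is transcendental over $k$. It defines an open homomorphism $G_K\to\Pi_X$ over $G_k$, where $X=\mathbb P^1_k\setminus\{0,1,\infty\}$.

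Apply Theorem 4.1 to the composite $G_L\to G_K\to\Pi_X$. It shows that the induced map $G_F\to G_k$ arises from a unique embedding $k\hookrightarrow F$.

The given homomorphism therefore factors through an open homomorphism $G_L\to G_{K\otimes_kF}$ over $G_F$. By the relative theorem, this arises from a unique $F$-embedding $K\otimes_kF\hookrightarrow L$. Uniqueness follows as in 5.1. ∎
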